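\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RM}{\mathbb R}
\newcommand{\CM}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pp}{\mathsf p}
\newcommand{\ww}{\mathsf w}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\d}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
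\DeclareMathOperator{\dn}{dn}

\title{A critical slope for the three-dimensional stability of periodic roll waves
of the free-surface Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
{\bf 2020 MR Subject Classification}: 35B35, 35B10, 35Q30, 76E17.
\end{center}

\begin{abstract}
We consider the planar periodic traveling waves that appear on a viscous film flowing down an incline, just above the critical Reynolds number. The flow obeys the three-dimensional free-surface Navier--Stokes equations, with fixed, sufficiently strong surface tension. We show that there is a critical slope, equal to $1/2$. On steeper inclines the waves are spectrally unstable. For slopes in $[1/12,1/2)$ there is a band of waves that are nonlinearly asymptotically stable: small localized three-dimensional perturbations give global solutions and decay uniformly at rate $t^{-1/2}$. No spectral hypothesis is made and no computer is used. The threshold is the slope at which the mean flux carried sideways by a slightly tilted wave train changes sign. The analysis also reduces the stability index of the generalized Kuramoto--Sivashinsky equation, in its Korteweg--de Vries limit, to the sign of an explicit cubic polynomial.
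\end{abstract}

\tableofcontents

\section{Introduction}

A viscous film running down an incline becomes unstable to long waves at a critical Reynolds number \cite{Be,Y}. It is then seen to carry regular trains of \emph{roll waves} \cite{CD}. The standard model near threshold is the generalized Kuramoto--Sivashinsky equation
\begin{equation}\label{gks}
u_t+uu_x+\varepsilon u_{xxx}+\delta(u_{xx}+u_{xxxx})=0 .
\end{equation}
Barker, Johnson, Noble, Rodrigues and Zumbrun \cite{BJNRZ1} proved that spectrally stable periodic waves of \eqref{gks} are nonlinearly stable. They located such waves numerically, and named a proof of spectral stability as the main open problem. In the Korteweg--de Vries (KdV) limit $\delta\to0$, that problem was reduced in \cite{JNRZ} to the sign of an index of Bar and Nepomnyashchy \cite{BN}. Barker \cite{Ba} determined the sign by interval arithmetic, and the conclusion was carried over to the St.~Venant equations in \cite{BJNRZ2}.

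These theorems concern one-dimensional models. The question behind them is whether \emph{the fluid itself} supports stable wave trains. For the free-surface Navier--Stokes equations, the flat film is known to be stable at subcritical Reynolds numbers under suitable conditions \cite{Ue}, and long-wave models have been justified well below threshold \cite{UI}. Roll waves have been constructed by local \cite{NTY} and, recently, global \cite{AW} bifurcation. We know of no published proof that any of them is stable. Moreover, a real film can be disturbed along the crests of its waves, and here the evidence has been discouraging: long-wave computations for vertical films find planar waves transversely unstable \cite{JD}. (See \cite{YZ} for the corresponding question for St.~Venant roll waves.)

In this paper we answer the question near onset, for strong surface tension. \emph{If the inclination $\theta$ satisfies $\tan\theta>1/2$, the planar waves are unstable. If $1/12\le\tan\theta<1/2$, there is a band of them that are nonlinearly asymptotically stable as solutions of the three-dimensional equations.} We have not found the threshold $\tan\theta=1/2$ in the literature, even as a formal prediction.

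The mechanism is easily described at the level of Whitham's modulation equations. Shift the wave $\bar h(x_1)$ by a slowly varying phase $\psi(x_2,t)$, and change its mean depth by $M(x_2,t)$. Deeper films carry faster waves, so $\psi_t\approx-4M$. A tilted wave train transports mass sideways, so $M_t+\Phi\psi_{x_2x_2}\approx0$ for some constant $\Phi$. This system is hyperbolic if $\Phi>0$ and elliptic if $\Phi<0$. We shall prove that
\[
\Phi\sim\tfrac23(\cot^2\theta-4)\,\av{\bar h'^2},
\]
where brackets denote the mean over a period. The negative term is viscous. The positive one comes from the interplay of inertia and hydrostatic pressure. Both are of higher order than every term retained in \eqref{gks} and in its usual two-dimensional extension, yet they govern the longest transverse waves.

To prove stability we must control all other frequencies too, in a limit where the planar spectrum collapses onto the imaginary axis. We reduce the spectral problem exactly to an equation for the surface. Its first-order growth rates are those considered in \cite{BN}, and we evaluate them in closed form using the squared eigenfunctions of KdV \cite{KSF,BD}. At low frequency we use the observation of \cite{JNRZ} that planar stability is an interlacing (subcharacteristic) property. A partial fraction expansion makes this observation quantitative enough to absorb the transverse terms. The nonlinear argument uses the phase modulation and time cutoff of \cite{JZ,JZN,BJNRZ1}; see \cite{OZ} for earlier multidimensional work. We combine these with a change of variables due to Beale \cite{B2} and with maximal regularity estimates.

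The rest of this section sets up the equations and states the results. Section~\ref{s:spec} contains the spectral analysis, and Section~\ref{s:non} the proof of nonlinear stability. Appendix~\ref{a:flat} treats the flat film, and Appendix~\ref{a:ex} constructs the waves.

\subsection{Equations and assumptions}

Let $x=(x_1,x_2)$ be coordinates on the plane, with $x_1$ pointing downhill, and let the fluid occupy $0<y<h(x,t)$. In units of the depth and the surface speed of the flat film, the equations are
\begin{equation}\label{ns}
\begin{aligned}
&R(u_t+u\cdot\nabla u)+\nabla p-\Delta u=2e_1,\qquad \dv u=0 &&\text{in }0<y<h,\\
&(p-\mathbb Du)N=(Gh-W\mathcal K)N,\qquad h_t=u\cdot N&&\text{on }y=h,\\
&u=0&&\text{on }y=0 .
\end{aligned}
\end{equation}
Here $\mathbb Du=\nabla u+\nabla u^T$, $N=(-\nabla h,1)$ and $\mathcal K=\dv(\nabla h/|N|)$. The normal component of gravity, $G=2\cot\theta$, has been absorbed in $p$. The Reynolds number is $R$, and $W>0$ measures surface tension. The flat film is $h=1$, $u=u_N(y)e_1$, with $u_N=2y-y^2$. The critical Reynolds number is $R_c=\frac54\cot\theta$. Throughout we assume
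\begin{itemize}
\item[(H)] $1/12\le\tan\theta<\infty$, that is, $0<R_c\le15$.
\end{itemize}

\subsubsection{Formulation on a fixed domain}

Given a speed $c$ and a function $\psi(x,t)$ with small derivatives $\d\psi=(\psi_t,\nabla\psi)$, we parametrize the fluid by
\[
\Theta(x,z,t)=\big(x_1+ct+\psi(x,t),\,x_2,\,Y(x,z,t)\big),\qquad 0<z<1 .
\]
Until Section~\ref{s:non}, $\psi=0$. We require $Y=0$ at $z=0$ and $Y=h$ at $z=1$, and that $Y$ be harmonic as a function of $z$ and the physical horizontal variables. Write $u\circ\Theta=(\det\nabla\Theta)^{-1}\nabla\Theta\,v$, so that $\dv v=0$. The unknown is $U=(v,Y)$, and $U_N$ denotes the flat film. The flux $Q=\int_0^1(v_1,v_2)\,dz$ satisfies $\dv Q=-v_3|_{z=1}$.

The momentum equation and the stress condition say that
\begin{equation}\label{weak}
\int\big(R(u_t+u\cdot\nabla u)-2e_1+\nabla\tilde p\big)\cdot\tilde w+\mathbb Du:\nabla\tilde w=0
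\end{equation}
for all divergence-free test fields $\tilde w$ vanishing at the bottom. Here $\tilde p$ is any extension of $Gh-W\mathcal K$; we take the one obtained by replacing $h$ with $Y(\cdot,z)$. If $\tilde w$ is transformed in the same way as $u$, then \eqref{weak} takes the form $\int F\cdot w+S:\nabla w=0$. Let $H$ be the Laplacian of $Y$ just described, and put $\cF(U,\d\psi)=(F,S,H)$. For any triple $f=(F,S,H)$, let $\cD f$ be the pair formed by this functional of $w$ and by $H$. Then \eqref{ns} becomes
\begin{equation}\label{sys}
\cD\cF(U,\d\psi)=0,\qquad
\d_t\big((1+\psi_{x_1})h\big)-\d_{x_1}\big((c+\psi_t)h\big)+\dv Q=0 .
\end{equation}

We measure functions on the \emph{cell} $(x,z)\in(0,1)^3$, $t\in(-1,0)$. Let $H^a_+$ consist of the functions whose $x$-derivatives of order at most two lie in $H^a((0,1)^3)$. Put $\cH^{a,b}=L^2_tH^a_+\cap H^1_tH^b_+$ and
\[
\X=\{(v,Y)\in\cH^{2,0}\times\cH^{3,2}:\ \dv v=0,\ (v,Y)|_{z=0}=0\},\qquad
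\Z=L^2_tH^0_+\times\cH^{1,-1}\times\cH^{1,0}.
\]
Right-hand sides of the kinematic equation, the second in \eqref{sys}, are measured in $L^2_tH^{7/2}$, and $\d\psi$ is measured in $C^5$. For any of these quantities, $\|U(t)\|_p$ is the $L^p(\RM^2)$ norm, with respect to $x$, of the cell norm of $U(x+\cdot,\cdot,t+\cdot)$. Covering a cell by its neighbors shows that $\|\cdot\|_p\le C\|\cdot\|_q$ for $p\ge q$. A solution of \eqref{sys} lying in $\X$ on each cell is a strong solution of \eqref{ns}, the pressure being recovered from \eqref{weak}.

\begin{lemma}\label{l:an}
$\cF$ is an analytic map from a neighborhood of $(U_N,0)$ in $\X\times C^5$ to $\Z$.
\end{lemma}
\begin{proof}
Let $B=H^2_xH^1_z\subset L^\infty$ and $M=H^2_xL^2_z=H^0_+$. Then $BB\subset B$, $BM\subset M$ and $MM\subset H^{-1}_+$. If $a\in\cH^{2,0}$, then
\[
a\in L^\infty_tB,\qquad \nabla a\in L^\infty_tM\cap L^2_tB,\qquad a_t,\ \nabla^2a\in L^2_tM .
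\]
Hence $\cH^{2,0}$ is a Banach algebra. It contains $v$ and $\nabla\Theta$. Now $S$ is a sum of terms $a\nabla a'$, with $a,a'$ analytic functions of $(v,\nabla\Theta)$. These terms lie in $\cH^{1,-1}$, since
$\d_t(a\nabla a')=a_t\nabla a'+\nabla(aa'_t)-a'_t\nabla a$.
Up to factors from the algebra, $F$ is a sum of terms $1$, $a_t$, $\nabla a$, $\Theta_t\nabla a$, $\nabla a\nabla a'$ and $\nabla^2a$. All lie in $L^2_tM$, because $\Theta_t\in L^2_tB$. Finally, $H$ is linear in $Y$, with coefficients depending only on derivatives of $\psi$.
\end{proof}

\subsubsection{Linearized equations and spectral stability conditions}

A \emph{planar roll wave} is a steady solution $\bar U(x_1,z)$ of \eqref{sys}, periodic in $x_1$, with $\bar v_2=0$. Let $\cL$ be the linearization of \eqref{sys} in $U$ at $(\bar U,0)$. A \emph{Bloch wave} is the product of $e^{\lambda t+i\xi\cdot x}$ and a function of $(x_1,z)$ with the period of $\bar U$. Here $\xi_1$ ranges over the Brillouin zone and $\xi_2$ over $\RM$. We call $\lambda$ a Bloch eigenvalue at $\xi$ if $\cL$ annihilates a nonzero wave of this form. The roll wave is \emph{spectrally unstable} if some Bloch eigenvalue has $\Re\lambda>0$. In analogy with \cite{BJNRZ1}, it is \emph{diffusively stable} if, for some $\eps,C>0$:
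\begin{itemize}
\item[(D1)] The only Bloch eigenvalue with $\Re\lambda\ge0$ is $\lambda=0$, at $\xi=0$.
\item[(D2)] For small $\xi$ there are exactly two small eigenvalues $\lambda_\pm(\xi)$, counted with multiplicity, and $\Re\lambda_\pm\le-\eps|\xi|^2$.
\item[(D3)] $|\lambda_\pm|\le C|\xi|$ and $|\lambda_+-\lambda_-|\ge\eps|\xi|$.
\end{itemize}

\subsection{Main results}

The waves are close to cnoidal waves. For an elliptic parameter $m\in(0,1)$, let $\kappa=1-m$ and $s(X)=\dn^2(X\,|\,m)$. Let $2\pi/\varpi$ be the period of $s$. Then $s'^2=\pp(s)$, where $\pp(\zeta)=4\zeta(1-\zeta)(\zeta-\kappa)$. Put
\[
s_j=\av{s^j},\qquad \sigma=\av{s'^2},\qquad \nu=\av{ss'^2}/\sigma,\qquad
\Xi=4\zeta^2+4\zeta(s-1-\kappa)+2\kappa-2s^2,
\]
and
\begin{equation}\label{Gamma}
\Gamma_r(\zeta)=\frac{r\av{(\nu-s)\Xi}+4\pp(\zeta)-4\sigma}{\zeta-s_1},\qquad
\zeta\in\Sigma:=[0,\kappa]\cup[1,\infty).
\end{equation}
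The numerator is a cubic in $\zeta$. Let $\cP$ be the open set of those $m$ for which $\Gamma_{12}<0$ on $\Sigma$. We show in Lemma~\ref{l:band} that $\cP$ is not empty.

\begin{theorem}\label{t:spec}
Assume {\rm(H)} and fix $m\in(0,1)$. There is $W_0$ such that the following holds for each $W\ge W_0$ and all sufficiently small $R-R_c>0$. System \eqref{ns} has a planar roll wave of mean depth one and period $2\pi/(\delta\varpi)$, where $\delta^2$ is comparable to $R-R_c$, with
\[
\bar h(x_1)=1+6\delta^2\big(s(\delta x_1)-s_1\big)+O(\delta^3),\qquad c=2+O(\delta^2).
\]
\begin{itemize}
\item[\rm(a)] If $\tan\theta>1/2$, this wave is spectrally unstable.
\item[\rm(b)] If $\tan\theta<1/2$ and $m\in\cP$, it satisfies {\rm(D1)--(D3)}.
\end{itemize}
\end{theorem}

We call initial data $(h_0,u_0)$ \emph{compatible} if $u_0$ is divergence free, vanishes at the bottom, and has no tangential stress at the surface. We write $U_0=(v_0,Y_0)$ for the corresponding value of $U$.

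\begin{theorem}\label{t:main}
Let $\bar U$ be a wave as in Theorem~\ref{t:spec}{\rm(b)}. There are $\eps_1,C>0$ such that all compatible data with
\[
E_0:=\|h_0-\bar h\|_{L^1\cap H^5(\RM^2)}+\|v_0-\bar v\|_{H^5(\RM^2\times(0,1))}\le\eps_1
\]
give rise to a global strong solution of \eqref{ns}. In the frame moving at speed $c$, with no phase shift,
\begin{equation}\label{decay}
\|h(t)-\bar h\|_{L^\infty}+\|v(t)-\bar v\|_{L^\infty}\le CE_0(1+t)^{-1/2},\qquad t\ge0 .
\end{equation}
Moreover, in the coordinates given by a suitable phase $\psi$, the $L^2$ norms of $h-\bar h$, $v-\bar v$ and $\d\psi$ obey the same bound.
\end{theorem}

\begin{remark}
Up to a positive factor, $\sup_\Sigma\Gamma_{12}$ is the index of \cite{BN,JNRZ}. Barker's computation \cite{Ba} thus shows that $\cP$ contains the range $0.9426\le\sqrt m\le0.9999983$. We do not use this fact.
\end{remark}

\begin{remark}
We do not compute $W_0$, and we do not treat $\tan\theta=1/2$ or the exactly vertical wall. The lower bound in (H) serves only to exclude shear instabilities of the flat film (Lemma~\ref{l:OS}). For $m\in\cP$ the instability in (a) is very weak: the proof confines it to $|\lambda|\le C\delta^6$ and $|\xi_2|\le C\delta^3$.
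\end{remark}

\section{Spectral stability and instability}\label{s:spec}

The parameters are chosen in the following order: $\theta$ and $m$; then $W$ large; then a small cutoff $k_0$; and finally $\delta$ small. Constants never depend on $\delta$. \emph{Starred} constants $\eps_*$, $C_*$, $O_*$ are independent of $W$ and $k_0$ as well; the estimates containing them hold for $\delta<\delta_0(W,k_0)$. We write $[k]=1+|k|$, and $\|\cdot\|$ for $L^2$ norms.

\subsection{The flat film}

Take $c=0$, linearize \eqref{sys} at $U_N$, and consider a mode $e^{\lambda t+ik\cdot x}(v,Y)(z)$ with right-hand side $(\cD f,g)$. Since \eqref{weak} does not depend on the parametrization, its linearization involves only $\eta=Y(1)$ and the Eulerian velocity perturbation $u=v-(\d_z(u_NY),0,-ik_1u_NY)$. The equations are $\Delta Y=H$ and
\begin{equation}\label{flat}
\begin{gathered}
\fa(u,w)+(G+W|k|^2)\eta\,\overline{w_3(1)}-2\eta\,\overline{w_1(1)}=\int_0^1F\cdot\bar w+S:\overline{\nabla w},\\
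(\lambda+ik_1)\eta-u_3(1)=g,
\end{gathered}
\end{equation}
where
\[
\fa(u,w)=\int_0^1R\big((\lambda+ik_1u_N)u+u_N'u_3e_1\big)\cdot\bar w+\tfrac12\mathbb Du:\overline{\mathbb Dw}.
\]
The following is proved in Appendix~\ref{a:flat}.

\begin{proposition}\label{p:flat}
Assume {\rm(H)}, and let $W$ be large. For each $k_0>0$ there is $\eps_0>0$ with the following property. Suppose that $|R-R_c|\le\eps_0$, $\Re\lambda\ge-\eps_0$, $|\Im k|\le\eps_0$ and $|\lambda|+|k|\ge k_0/16$. Then the problem above is uniquely solvable, and the cell norm of the solution is at most a fixed multiple of that of $(f,g)$.
\end{proposition}

For small $(\lambda,k)$ the form $\fa$ is coercive, because $|u_3|\le|k|\|u\|$. We may therefore drop the kinematic equation and prescribe $\eta$ instead. The solution is analytic in $(\lambda,k)$. Let $q(\lambda,k)\eta$ be its flux when $f=0$. Let $q_2(\lambda,k;\lambda',k')$ be the symmetric symbol of the streamwise flux generated at second order by two planar modes of the surface. The Taylor coefficients of $q$ and $q_2$ solve the same uniquely solvable recursion as those of Benney's long-wave expansion \cite{Bn}, so they coincide with them. To first order, the linear transverse flux is $-\frac G3h_{x_2}$, and for planar flows
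\begin{equation}\label{benney}
Q_1=\tfrac23h^3-\tfrac G3h^3h_{x_1}-R\big(\tfrac5{12}h^4h_t+\tfrac3{10}h^6h_{x_1}\big)+\cdots.
\end{equation}
Surface tension enters as $q=q^0+W|k|^2q^1$, where $ik\cdot q^1=|k|^2(\frac13+O(|\lambda|+|k|))$.

Factor the dispersion relation as $\lambda+ik\cdot q=e(\lambda,k)(\lambda-\lambda_*(k))$, so that $e=1-\frac5{12}Rik_1+\cdots$. Put $\mathfrak b=q_2/e(\lambda+\lambda',k+k')$. Then
\begin{align}
\lambda_*(k)&=-2ik_1+\tfrac8{15}(R-R_c)k_1^2-\tfrac G3k_2^2+ik_1(c_3k_1^2+c_3'k_2^2)-c_4k_1^4+O(|k_1|^5+k_2^2|k|^2),\label{disp}\\
\mathfrak b&=2+\tfrac12id_0(k+k')+O\big(|k|^2+|k'|^2+|\lambda+2ik|+|\lambda'+2ik'|\big),\label{quad}
\end{align}
with $d_0=\frac{16}5R-G$ and $c_3=2+\frac{32}{63}R(R-R_c)$. The value of $d_0$ follows from \eqref{benney}. Both coefficients are classical, and are derived in the present normalization in \cite[Section 3]{UI}. About $c_3'$ and $c_4-W/3$ we need only that they are real and independent of $W$. Evaluating at $R=R_c$, we set
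\[
\gamma=c_4/2,\qquad D=3d_0/\gamma,\qquad r=12-D .
\]
Thus $\gamma\to\infty$ and $r\to12$ as $W\to\infty$.

\subsection{Reduction to an equation for the surface}

Let $X=\delta x_1$. Let $\Pi$ be the projection onto the Fourier modes $|n|\le n_\delta$, where $n_\delta$ is an integer with $k_0/8\le\delta\varpi n_\delta\le k_0$. The next statement, proved in Appendix~\ref{a:ex}, contains the existence part of Theorem~\ref{t:spec}.

\begin{proposition}\label{p:ex}
For small $R-R_c>0$ there are $\delta$ and a planar roll wave with $\Pi(\bar h-1)=6\delta^2\varphi(X)$, $\av\varphi=0$ and $c=2+2\delta^2\hat c$, such that
\[
\|\varphi-(s-s_1)\|_{H^{12}}+|\hat c-\hat c_0|=O(\delta),\qquad \hat c_0=4(1+\kappa)-12s_1,
\]
\[
a:=\frac{4(R-R_c)}{15\gamma\delta^2}\longrightarrow a_0:=12\nu-4(1+\kappa)-D(\nu-s_1)>0 .
\]
In $\X$, uniformly over all cells, $\bar U=U_N+U^{(1)}+O(\delta^4)$, where $U^{(1)}=O(\delta^2)$ is the flat linear response to the surface $6\delta^2\varphi$. The derivatives $\d_{x_1}^j\bar U$, $j\le4$, also lie in $\X$.
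\end{proposition}

We scale the spectral parameters by
\begin{equation}\label{scale}
\xi_1=\delta K,\qquad \mu=\frac{G\xi_2^2}{6\delta^3},\qquad \lambda=2\delta^3(\Lambda-\mu),\qquad K_n=K+n\varpi .
\end{equation}
Note that $\Re\lambda\ge0$ means $\Re\Lambda\ge\mu$.

Measure a Bloch wave by the mean square, over $x$, of its cell norm. Its Fourier modes are orthogonal for this norm. The $n$th mode has frequency $\lambda-ic\delta K_n$ in the laboratory frame, and this shift changes cell norms by a bounded factor. By Lemma~\ref{l:an}, $\cL$ differs from the flat operator by $O(\delta^2)$. Proposition~\ref{p:flat} and a Neumann series therefore give two facts, for $\Re\lambda\ge-\eps_0/2$.
\begin{itemize}
\item[(i)] If $|\lambda|\ge k_0$ or $|\xi_2|\ge k_0$, then $\cL$ is invertible on Bloch waves, with a uniform bound.
\item[(ii)] If $|\lambda|,|\xi_2|\le Ck_0$, the same holds for the \emph{modified problem}. In this problem the low modes of the kinematic equation are dropped, and the low modes $\eta=\sum_{|n|\le n_\delta}\eta_ne^{iK_nX}$ of the surface perturbation are prescribed. The solution is analytic for $|\Im K|\le1$ and $|\Im\xi_2|\le\eps_0/2$.
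\end{itemize}
Insert the solution from (ii), with zero data, into the dropped equations, and divide each by $2\delta^3e$. Call the result $T(\Lambda,K,\mu)\eta$. In region (ii) the Bloch eigenvalues are the points where the matrix $T$ is singular. By reflection symmetry, $T$ depends on $\xi_2$ only through $\mu$.

\begin{lemma}\label{l:red}
We have $(T\eta)_n=d_n\eta_n+iK_nf_n+g_n$, where $\|g\|\le C\delta^2|\mu|\|\eta\|$ and
\begin{gather*}
d_n=\Lambda-l(K_n)+\mu\tau_n,\qquad \tau_n=-3i(c_3'/G)\,\delta K_n+O(\delta^2|K_n|^2+|\xi_2|^2),\\
l(K):=\frac{\lambda_*(\delta K,0)+ic\delta K}{2\delta^3}=i\hat cK+iK^3+\gamma\delta(aK^2-K^4)+O(\delta^2[K]^5),\\
f=\Pi(12\varphi\eta+\delta\mathcal R\eta),\qquad
\|\mathcal R\eta-\gamma D(\varphi\eta)'\|\le C\big(\delta\|\eta\|_{H^2}+\delta^2|\Lambda|\|\eta\|\big).
\end{gather*}
The operator $\mathcal R$ is independent of $\mu$, and $\d_\Lambda\mathcal R=O(\delta^2)$. At $(\Lambda,K,\mu)=0$, the choice $\eta=\varphi'$ gives $T\eta=0$ and $f_0=0$.
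\end{lemma}
\begin{proof}
The flat part of the flux gives $d_n$, by \eqref{disp}. The rest of the flux is analytic and $O(\delta^2\|\eta\|)$, and its contribution to $T$ is even in $\xi_2$. By Cauchy's estimates, replacing $(\lambda,\xi_2)$ by $(2\delta^3\Lambda,0)$ in that contribution costs $O(\delta^{-1}|\xi_2|^2)=O(\delta^2|\mu|)$. This difference is $g$.

For $\xi_2=0$, the first correction in the Neumann series is the interaction of $\eta$ with $U^{(1)}$, and the error is $O(\delta^4)$. Hence $f_n=6\sum_j\mathfrak b\,\varphi_j\eta_{n-j}$, up to an operator of norm $O(\delta^2)$. The bound on $\mathcal R$ follows from \eqref{quad} and Young's inequality, and that on $\d_\Lambda\mathcal R$ from Cauchy's estimate in $\lambda$. The last assertion holds because $\cL\bar U_{x_1}=0$ and the flux of $\bar U_{x_1}$ has mean zero.
\end{proof}

\subsection{The KdV limit}

Formally $T\to\Lambda-L$ as $\delta\to0$, where $L=-\d_X\mathsf H$ and $\mathsf H=\d_X^2+12s-4(1+\kappa)$. The eigenfunctions of $L$ are known \cite{KSF,BD}. The simplicity asserted below was assumed in \cite{JNRZ} and verified by computer, on a range of $m$, in \cite{Ba}.

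\begin{lemma}\label{l:kdv}
For $\zeta$ in the interior of $\Sigma$ and $b=\pm\sqrt{-\pp(\zeta)}$, let
\[
\ww=(s-\zeta)\exp\Big(ib\int_0^X\frac{dX'}{s-\zeta}\Big),\qquad \eta=\ww'.
\]
\begin{itemize}
\item[\rm(a)] $L\eta=-4ib\eta$. These are all the nonzero Bloch eigenvalues of $L$, and each is algebraically simple.
\item[\rm(b)] Zero is an eigenvalue only for $K=0$, where it is triple. It splits into three eigenvalues $iK\alpha_j(K)$, which correspond to $\zeta$ near $0$, $\kappa$ and $1$. The $\alpha_j$ are real and continuous, and the $\alpha_j(0)$ are distinct.
\item[\rm(c)] $\Im\av{(a_0+D(s-s_1))\bar\eta\eta'-\bar\eta'\eta''}=\Gamma_r(\zeta)\,\Im\av{\bar\ww\ww'}$, and $\Im\av{\bar\ww\ww'}\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathsf V=1+\kappa-2s-\zeta$. Taylor's formula for the cubic $\pp$ gives
\begin{equation}\label{ric}
4\mathsf V(s-\zeta)^2=2(s-\zeta)s''-s'^2+\pp(\zeta).
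\end{equation}
This says that $\sqrt\ww$ solves $\phi''=\mathsf V\phi$. Hence $\ww'''=4\mathsf V\ww'+2\mathsf V'\ww$, and $\mathsf H\ww'=4(s-\zeta)\ww'-4s'\ww=4ib\ww$.

The Floquet exponent of $\ww$ is $\vartheta=b\av{(s-\zeta)^{-1}}$. Since $(s'/(s-\zeta))'$ has mean zero, we find
\[
d\vartheta/d\zeta=2(s_1-\zeta)/b .
\]
Let $b>0$. Evaluating the integral near the extrema of $s$ shows that $\vartheta$ increases from $0$ to $\varpi$ on $(0,\kappa)$, and decreases from $-\varpi$ to $-\infty$ on $(1,\infty)$. With both signs of $b$, each exponent in $\RM\setminus\{0,\pm\varpi\}$ occurs exactly once.

We claim that equal eigenvalues never have exponents differing by a nonzero multiple of $\varpi$. It suffices to consider $b>0$ and two roots $\zeta_1\in(0,\kappa)$, $\zeta_3>1$ of $\pp=-b^2$. Let $\zeta_2\in(0,\kappa)$ be the third root. As $\zeta_1$ goes from $0$ to $\kappa$, the difference $\vartheta(\zeta_1)-\vartheta(\zeta_3)$ goes from $\varpi$ to $2\varpi$. Its derivative is $2/b$ times
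\[
s_1-\zeta_1-(\zeta_3-s_1)\frac{\zeta_1-\zeta_2}{\zeta_3-\zeta_2}\ \ge\ \frac{s_1(\zeta_1+\zeta_3)-2\zeta_1\zeta_3}{\zeta_3}.
\]
Now $\zeta_1\zeta_3\le\kappa$ by Vi\`ete's formulas, and $s_1>\sqrt\kappa$ because $s(X)s(X+\pi/\varpi)=\kappa$. So the derivative is positive, and the claim follows.

Fix $K$, and take $\rho$ large and at distance at least $\varpi/4$ from all $|K_n|$. On $|\Lambda|=\rho^3$ we have $\|(\Lambda+\d_X^3)^{-1}\d_X\|=O(1/\rho)$. Thus $L$ has as many eigenvalues inside this circle as there are $n$ with $|K_n|<\rho$. Since $-4ib=i\vartheta^3+O(\vartheta)$ at infinity, we have exhibited that many distinct eigenvalues when $K\neq0$. The case $K=0$ follows by continuity. This proves (a).

Next, $d(-4b)/d\vartheta=\pp'(\zeta)/(s_1-\zeta)$. At $\zeta=0,\kappa,1$ this takes the values
\[
-\frac{4\kappa}{s_1}<\frac{4\kappa m}{s_1-\kappa}<\frac{4m}{1-s_1},
\]
where we used $s_1>\sqrt\kappa$ again. This proves (b).

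For (c), note that $\Xi=4\mathsf V(s-\zeta)-s''$. Differentiating $\Im\bar\ww\ww'=b(s-\zeta)$ and using the equation for $\ww'''$, we get
\[
\Im\bar\eta\eta'=-b\,\Xi,\qquad \Im\bar\eta'\eta''=4b(\mathsf V\Xi+s'^2).
\]
Finally, $a_0+D(s-s_1)+4\mathsf V=r(\nu-s)+4(s-\zeta)$, while \eqref{ric} gives $\av{(s-\zeta)\Xi}=\pp(\zeta)-2\sigma$.
\end{proof}

\begin{lemma}\label{l:band}
The set $\cP$ is not empty.
\end{lemma}
\begin{proof}
The number $\nu$ is the mean of the measure $\sqrt{\pp(s)}\,ds$ on $[\kappa,1]$. For $\kappa=0$ it is $4/7$. The density relative to the case $\kappa=0$ is increasing in $s$, and it is decreasing after $[\kappa,1]$ is mapped affinely onto $[0,1]$. Hence $\frac47\le\nu\le\frac47+\frac37\kappa$.

Also $s_1=\mathbf E/\mathbf K$, in terms of complete elliptic integrals. This tends to $0$ as $\kappa\to0$. At $\kappa=1/200$ it exceeds $1/4.1$, because $\mathbf E\geq1$ and $\mathbf K<(1+\kappa/4)\log(4/\sqrt\kappa)$. So we may choose $\kappa<1/200$ with $\nu-s_1=1/3$. The numerator of $\Gamma_{12}$ is then four times
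\begin{equation}\label{cubic}
-4(\zeta-1)^2(\zeta-\kappa)-2\kappa-12A\zeta+6B-\sigma,\qquad A=s_2-\nu s_1,\quad B=s_3-\nu s_2 .
\end{equation}
Averaging $s''$ and $(ss')'$ gives
\[
3s_2=2(1+\kappa)s_1-\kappa,\qquad 5s_3=4(1+\kappa)s_2-3\kappa s_1,\qquad 5\sigma=4(1+\kappa)s_2-8\kappa s_1 .
\]
From $\nu\in[.5714,.5736]$ and $s_1\in[.238,.2403]$ we obtain
\[
s_2\in[.157,.161],\quad A\in[.019,.026],\quad B\in[.034,.038],\quad\sigma\in[.123,.130].
\]
So \eqref{cubic} exceeds $.06$ on $[0,\kappa]$ and is below $-.12$ on $[1,\infty)$. Since $\kappa<s_1<1$, it follows that $\Gamma_{12}<0$ on $\Sigma$.
\end{proof}

\subsection{High-frequency analysis}

\begin{lemma}\label{l:high}
Bloch eigenvalues with $\Re\lambda\ge0$ satisfy $|\Lambda|\le C$.
\end{lemma}
\begin{proof}
By (i) we are in region (ii). Let $T\eta=0$ and $\|\eta\|=1$, and suppose that $|\Lambda|=\rho^3$ is large. We have $\delta\rho\le C$ and $0\le\mu\le\Re\Lambda$. Lemma~\ref{l:red} gives
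\[
\|\mathcal R\eta\|\le C(\|\eta\|_{H^1}+\rho),\qquad\|f\|\le C,\qquad\|g\|\le C\delta^2\Re\Lambda\le C\rho .
\]
Since $\tau_n$ and $\delta K_n$ are $O(k_0)$, we have $|d_n|\ge\eps(\rho+|K_n|)^3$ unless $\rho/2\le|K_n|\le2\rho$ and $K_n\Im\Lambda>0$. For the remaining indices, $\Re d_n\ge\eps(\Re\Lambda+\delta\rho^4)$. If $\Re\Lambda\le\rho^2$, their $\Im d_n$ are separated by $\eps\rho^2$. Thus in all cases $|d_n|\ge\eps(\rho+|K_n|)^2$, except for at most one index $n_*$, which has $|K_{n_*}|\sim\rho$.

For $n\ne n_*$ we use $\eta_n=-(iK_nf_n+g_n)/d_n$. This shows that $n_*$ exists, that $|\eta_{n_*}|\ge1/2$, and that $\|\eta\|_{H^1}\le C\rho$. It also gives
\[
\sum_{n\ne n_*}|\Im f_n\bar\eta_n|\le\sum_{n\ne n_*}\Big(\frac{|K_n||\Re d_n|}{|d_n|^2}|f_n|^2+\frac{|f_n||g_n|}{|d_n|}\Big)\le C(\rho^{-2}\Re\Lambda+\delta\rho).
\]
Solving the equation of index $n_*$ for $f_{n_*}$ instead, we find
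\[
|\Im f_{n_*}\bar\eta_{n_*}|\ge\eps(\rho^{-1}\Re\Lambda+\delta\rho^3).
\]
But $\varphi$ is real, so $\sum_n\Im f_n\bar\eta_n=\delta\Im\av{\bar\eta\,\mathcal R\eta}=O(\delta\rho)$. These three estimates are incompatible for large $\rho$.
\end{proof}

\subsection{Mid-frequency analysis}

Now let $(\Lambda,\mu)$ range over a large fixed ball of $\CM^2$, and $K$ over a small complex neighborhood of $[-\varpi/2,\varpi/2]$. There $|1-l(K_n)|\ge\eps[K_n]^3$. With $l_0(K)=i\hat c_0K+iK^3$, put
\[
\hat T_\delta=(1-l)^{-1}T\Pi+(I-\Pi),\qquad \hat T_0=(1-l_0)^{-1}(\Lambda-L).
\]
By Lemma~\ref{l:red}, as operators on $H^1$,
\begin{equation}\label{close}
\hat T_\delta-\hat T_0=O(\delta),\qquad \hat T_\delta-\hat T_\delta|_{\mu=0}=O_*(\delta\mu).
\end{equation}
The second constant is starred because the only term of order $\delta\mu$ comes from $c_3'$.

Since $\hat T_0-I$ is compact, we can eliminate all but a fixed finite number of modes, keeping $n=0$. Let $E_\delta(\Lambda,K,\mu)$ be the determinant of the resulting Schur complement. It is analytic and satisfies the analog of \eqref{close}. Its zeros are the Bloch eigenvalues. The zeros of $E_0$ are the eigenvalues of $L$, with their multiplicities.

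\begin{lemma}\label{l:mid}
Let $\Lambda^0\ne0$ be an eigenvalue of $L$ at $K^0$, with parameter $\zeta$. As $\delta\to0$, $\mu\to0$ and real $K\to K^0$, the function $E_\delta$ has exactly one zero $\Lambda$ near $\Lambda^0$, and
\[
\Re\Lambda=\gamma\delta\big(\Gamma_r(\zeta)+o(1)\big).
\]
\end{lemma}
\begin{proof}
The zero is simple, and by \eqref{close} it moves by $O(\delta\mu)$ with $\mu$. So let $\mu=0$. A suitably normalized null vector $\eta$ converges to $\ww'$ in $H^1$, and the equation bounds it in $H^2$. Multiply the $n$th equation by $\bar\eta_n/K_n$ and take real parts:
\[
\sum_n\Re\big(\Lambda-l(K_n)\big)\frac{|\eta_n|^2}{K_n}=\delta\Im\av{\bar\eta\,\mathcal R\eta}.
\]
If $K^0=0$, the term $n=0$ is harmless, since $\eta_0=O(K)$. We have $\sum|\eta_n|^2/K_n\to\Im\av{\bar\ww\ww'}$. Divide by $\gamma\delta$, pass to the limit using the $H^2$ bound, and apply Lemma~\ref{l:kdv}(c).
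\end{proof}

\subsection{Low-frequency analysis}

By Weierstrass preparation, on a fixed polydisc about the origin $E_\delta$ is a nonvanishing factor times a monic cubic $P_\delta$ in $\Lambda$. The coefficients of $P_\delta$ are given by contour integrals of $\d_\Lambda E_\delta/E_\delta$. So \eqref{close} yields
\begin{equation}\label{P}
P_\delta=\prod_{j=1}^3(\Lambda-iK\alpha_j)+\delta P^1(\Lambda,K)+\delta\mu Z(\Lambda,K,\mu),\qquad |P^1|\le C,\quad|Z|\le C_* ,
\end{equation}
with $P^1$ and $Z$ analytic and depending on $\delta$.

\subsubsection{Planar perturbations}

Let $\mu=0$, and use a basis of the domain of $T$ that contains $\varphi'$. By Lemma~\ref{l:red}:
\begin{equation}\label{struct}
\text{\parbox{.82\textwidth}{the row $n=0$ and the column $\varphi'$ of $T$ vanish at the origin, and their common entry vanishes to second order.}}
\end{equation}
So $P_\delta$ vanishes to second order in $(\Lambda,K)$, and $P^1=a_2\Lambda^2+a_1\Lambda iK+a_3(iK)^2$. The coefficients $a_j(K)$ are analytic and uniformly bounded. They are real at $K=0$, because the equations are real. For small real $K$, partial fractions give
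\begin{equation}\label{pf}
\mathsf m:=\frac{P_\delta(\Lambda,K,0)}{\prod_j\Delta_j}=1+\delta\sum_{j=1}^3\frac{r_j(K)}{\Delta_j},\qquad
\Delta_j=\Lambda-iK\alpha_j,\quad r_j=\frac{a_2\alpha_j^2+a_1\alpha_j+a_3}{\prod_{i\ne j}(\alpha_j-\alpha_i)} .
\end{equation}
The $r_j$ are equicontinuous in $K$, and $|\Im r_j|\le C|K|$. For fixed $K\ne0$ the zeros are $iK\alpha_j-\delta r_j+O(\delta^2)$. Lemma~\ref{l:mid} and equicontinuity then imply
\begin{equation}\label{rj}
(r_1,r_2,r_3)(0)\to-\gamma\big(\Gamma_r(0),\Gamma_r(\kappa),\Gamma_r(1)\big)\qquad(\delta\to0).
\end{equation}
With $\bar r=\sum r_j(0)$, we have $P_\delta(\Lambda,0,0)=\Lambda^2(\Lambda+\delta\bar r)$.

\begin{lemma}\label{l:low}
Let $m\in\cP$, and let $K\in\RM$ and $\delta$ be small, with no condition on their ratio.
\begin{itemize}
\item[\rm(a)] The zeros of $P_\delta(\cdot,K,0)$ satisfy $\Re\Lambda\le-\eps\delta K^2$.
\item[\rm(b)] If $\Re\Lambda\ge0$, then $|P_\delta(\Lambda,K,0)|\ge\eps_*\gamma\delta(|\Lambda|+|K|)\Re\Lambda$.
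\item[\rm(c)] If $K/\delta$ is small, the zeros are $\Lambda_j=iK(\beta_j+o(1))$, $j=1,2$, and $\Lambda_3=-\delta\bar r+O(K)$. The $\beta_j$ are real, $|\beta_j|\le C_*$ and $|\beta_1-\beta_2|\ge\eps_*$.
\end{itemize}
\end{lemma}
\begin{proof}
By continuity we may take $K\ne0$. For large $W$, \eqref{rj} gives $\eps_*\gamma\le\Re r_j\le C_*\gamma$. Let $\Delta=\min|\Delta_j|$, and let $M$ be a large constant. If $\Delta\le M\delta|K|$, one term of the sum in \eqref{pf} is at least of order $1/|K|$, while the others are $O(\delta/|K|)$. In that case $|\mathsf m|\ge\eps_*\gamma\delta/\Delta$. If $\Delta>M\delta|K|$, the $\Im r_j$ contribute $O(1/M)$ to $\mathsf m$, and so
\[
\Re\mathsf m\ge\frac12+\delta\Re\Lambda\sum_j\frac{\Re r_j}{|\Delta_j|^2}.
\]
A zero must fall under the second case, and then $\Re\Lambda\le-\eps\Delta^2/\delta$. This proves (a).

If $\Re\Lambda\ge0$, both cases give $|\mathsf m|\ge\eps_*\gamma\delta\Re\Lambda/\Delta^2$, because $\Re\Lambda\le\Delta$. Since $\prod|\Delta_j|\ge\eps_*\Delta^2(|\Lambda|+|K|)$, (b) follows.

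For (c), put $\Lambda=iK\beta$. The equation becomes $iK/\delta+\sum r_j/(\beta-\alpha_j)=0$. At $K=0$ it has one simple root in each of the two intervals between the $\alpha_j$. These roots stay at distance $\eps_*$ from the poles, because the $r_j$ are positive and comparable. The third zero is read off from the coefficient of $\Lambda^2$.
\end{proof}

\subsubsection{The transverse flux}

By Lemma~\ref{l:low}(b), large $\gamma$ controls every term of $Z$ except the constant one. We now compute that term. Let $\omega(x_1,y)$ be the periodic solution, in the fluid domain of the wave, of the coercive problem
\begin{equation}\label{omega}
R(\bar u-ce_1)\cdot\nabla\omega-\Delta\omega=2,\qquad\omega|_{y=0}=0,\qquad N\cdot\nabla\omega|_{y=\bar h}=0 .
\end{equation}
This is the flow along the crests that gravity would drive if it acted in that direction. Write $\iint$ for the mean over $x_1$ of the integral over $0<y<\bar h$, and define
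\[
\Phi=\iint(\bar u_1-\omega).
\]

\begin{lemma}\label{l:Z}
Suppose that $\bar r\ge\eps_*\gamma$. Then $\Omega:=Z(0,0,0)/\bar r$ is real, and
\[
\Omega=\big(12+O_*(1/\gamma)\big)\frac{\Phi}{2G\delta^3}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: tilting the wave.} In physical variables, the linearized equations have the steady solution
\begin{equation}\label{tilt}
u=x_2\bar u_{x_1}+(\bar u_1-\omega)e_2,\qquad p=x_2\bar p_{x_1},\qquad h=x_2\bar h_{x_1}.
\end{equation}
Indeed, only the $e_2$ components of the momentum equation and the stress condition need checking. They read
\[
R(\bar u-ce_1)\cdot\nabla u_2-\Delta u_2=-\bar p_{x_1},\qquad
N\cdot\nabla u_2+N\cdot\bar u_{x_1}=(\bar p-G\bar h+W\bar{\mathcal K})N_1 .
\]
By the $e_1$ components of \eqref{ns}, $\bar u_1$ satisfies the same equations with an added source $2$. So $u_2=\bar u_1-\omega$ solves them.

Now consider the modified problem with $\lambda=\xi_1=0$ and $\eta=\Pi\bar h_{x_1}=6\delta^3\varphi'$. By uniqueness, the $\xi_2$-derivative of its solution at $\xi_2=0$ is $i$ times \eqref{tilt}. The mean transverse flux is therefore $i\xi_2\Phi+O(\xi_2^3)$. Being odd in $\xi_2$, it keeps this form when $\lambda=O(\xi_2^2)$. By \eqref{scale},
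\begin{equation}\label{corner}
\d_\mu(T\varphi')_0\big|_{(\Lambda,K,\mu)=0}=-\frac{6\delta^3}{G}\cdot\frac{\Phi}{12\delta^6}=-\frac{\Phi}{2G\delta^3}.
\end{equation}

\emph{Step 2: the determinant.} Let $K=0$, and split functions into constants and functions of mean zero. For $\mu=0$, the row $n=0$ of $\hat T_\delta$ is $\eta\mapsto\Lambda\eta_0$. Let $T^\circ(\Lambda)$ be the mean-zero block, and $E^\circ$ its determinant in the above sense. Then $E_\delta=\Lambda E^\circ$, and $E^\circ$ is a nonvanishing factor times $\Lambda(\Lambda+\delta\bar r)$.

By Cramer's rule, $(T^\circ)^{-1}$ has a simple pole at $0$, with residue $\mathsf R=O_*(1/(\delta\gamma))$. Its range is spanned by $\varphi'$, and $\mathsf R\,\d_\Lambda T^\circ(0)\varphi'=\varphi'$. By Lemma~\ref{l:red}, at the origin
\[
\hat T_\delta1=12\,\d_\Lambda T^\circ(0)\varphi'+O_*(\delta),
\]
because $\gamma D$ does not depend on $W$. Hence $\mathsf R\hat T_\delta1=(12+O_*(1/\gamma))\varphi'$. Taking the Schur complement of the mean-zero block, differentiating in $\mu$ and letting $\Lambda\to0$, we get
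\[
\d_\mu E_\delta(0)=-(E^\circ)'(0)\,\big(\d_\mu T\,\mathsf R\hat T_\delta1\big)_0,\qquad \tfrac12\d_\Lambda^2E_\delta(0)=(E^\circ)'(0).
\]
By \eqref{P} the ratio of these numbers is $\Omega$. It is real because the equations are. Now use \eqref{corner}.
\end{proof}

\begin{lemma}\label{l:Phi}
$\Phi=\frac23(\cot^2\theta-4)\av{\bar h_{x_1}^2}+O(\delta^7)$, and $\av{\bar h_{x_1}^2}=36\sigma\delta^6+O(\delta^7)$.
\end{lemma}
\begin{proof}
Write $x$ for $x_1$, and let $u^0=2\bar hy-y^2$. Note that $\bar h-1=O(\delta^2)$, $\bar h_x=O(\delta^3)$ and $\bar h_{xx}=O(\delta^4)$. Expand the linear response in Proposition~\ref{p:ex} to first order in the wave number. With errors in mean-square $H^1$ norm,
\begin{equation}\label{first}
\bar u_1=u^0+\bar h_xA(y)+O(\delta^4),\qquad\bar u_3=-y^2\bar h_x+O(\delta^4),\qquad\omega=u^0+\bar h_xA_0(y)+O(\delta^4).
\end{equation}
Here $A_0''=R(2y^2-4y)$ and $A''=A_0''+G$, and both functions satisfy $A(0)=A'(1)=0$. The third expansion holds because $u^0+\bar h_xA_0$ solves \eqref{omega} up to residuals $O(\delta^4)$.

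The errors in \eqref{first} are much larger than $\Phi$. The required accuracy comes from the exact energy balances
\[
2\iint\omega=\iint\omega_x^2+\omega_y^2,\qquad
2\iint\bar u_1=\iint4\bar u_{1x}^2+(\bar u_{1y}+\bar u_{3x})^2 .
\]
In these, the transport terms drop out because $\bar u-ce_1$ is tangent to the boundary. The surface term is a multiple of $\av{(G\bar h-W\bar{\mathcal K})\bar h_x}=0$. Moreover, every $\phi$ vanishing at the bottom satisfies
\[
\iint(\phi_y-u^0_y)^2=\iint\phi_y^2-4\phi+2u^0 .
\]
Apply this to $\omega$ and to $\bar u_1$, use the balances, and subtract:
\[
2\Phi=\iint\omega_x^2+(\omega_y-u_y^0)^2-4\bar u_{1x}^2-2\bar u_{1y}\bar u_{3x}-\bar u_{3x}^2-(\bar u_{1y}-u^0_y)^2 .
\]
Since $u^0_y=2(\bar h-y)$ vanishes at the surface, an integration by parts gives
\[
2\iint\bar u_{1y}\bar u_{3x}=-4\iint\bar h_x\bar u_3+O(\delta^7)=\tfrac43\av{\bar h_x^2}+O(\delta^7).
\]
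The other terms are squares of quantities $O(\delta^3)$, so \eqref{first} suffices for them. We obtain
\[
2\Phi=\Big(\frac43-\frac{16}3-\frac43+\int_0^1(A_0'^2-A'^2)\Big)\av{\bar h_x^2}+O(\delta^7).
\]
Finally, $A'=A_0'-G(1-y)$ and $\int_0^1(1-y)A_0'=\frac8{15}R=\frac G3+O(\delta^2)$. So the integral is $\frac13G^2+O(\delta^2)$, and $G=2\cot\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:spec}}

\emph{Instability.} Let $\tan\theta>1/2$. If $\Gamma_{12}$ is positive somewhere on $\Sigma$, then so is $\Gamma_r$ for large $W$. Lemma~\ref{l:mid}, with $\mu=0$, then gives an unstable eigenvalue.

Otherwise $\Gamma_{12}\le0$ on $\Sigma$. It cannot vanish at all three of $0,\kappa,1$, since its numerator would then be $4\pp$, making $\Gamma_{12}>0$ on $(0,\kappa)$. So $\bar r\ge\eps_*\gamma$ by \eqref{rj}, and Lemmas~\ref{l:Z} and~\ref{l:Phi} give $\Omega<0$. For fixed $\delta$,
\[
P_\delta(\Lambda,0,\mu)=\delta\bar r(\Lambda^2+\Omega\mu)+O(|\Lambda|^3+\mu|\Lambda|+\mu^2).
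\]
As $\mu\downarrow0$ there is a zero $\Lambda\sim\sqrt{|\Omega|\mu}$. It has $\Re\Lambda>\mu$, that is, $\Re\lambda>0$.

\medskip
\emph{Stability.} Let $\tan\theta<1/2$ and $m\in\cP$. For large $W$ we have $\Gamma_r<0$ on $\Sigma$, and $0<\Omega\le C\delta^3$. Consider any sequence of Bloch eigenvalues with $\Re\Lambda\ge\mu$ and $\delta\to0$. By Lemma~\ref{l:high}, a subsequence of the $\Lambda$ converges to an eigenvalue of $L$. This limit is purely imaginary, so $\mu\to0$. By Lemma~\ref{l:mid} the limit is zero, and then $K\to0$. It therefore remains to treat small
\[
\rho:=|\Lambda|+|K|+\mu .
\]
The case $\mu=0$ is settled by Lemma~\ref{l:low}. Let $\mu>0$.

If $\Re\Lambda\ge\mu$, then \eqref{P} and Lemma~\ref{l:low}(b) give $\eps_*\gamma\rho\le|Z|\le\bar r|\Omega|+C_*\rho$. For large $\gamma$ this forces $\rho\le C\delta^3$.

Now take any zero with $\rho\le C\delta^3$. Dividing \eqref{P} by $\Lambda-\Lambda_3=\delta\bar r+O(\rho)$, we obtain
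\begin{equation}\label{two}
(\Lambda-\Lambda_1)(\Lambda-\Lambda_2)+\Omega\mu=O_*(\mu\rho/\gamma).
\end{equation}
Suppose that $\Re\Lambda\ge\mu/2-\eps\delta K^2$, with $\eps$ from Lemma~\ref{l:low}(a). Then $\Re(\Lambda-\Lambda_j)\ge\mu/2$ for $j=1,2$. By Lemma~\ref{l:low}(c), one of the two factors, say $\Lambda-\Lambda_2$, has modulus at least $\eps_*\rho$. Divide \eqref{two} by it and take real parts. Since $\Omega>0$,
\[
\frac\mu2\le\Re(\Lambda-\Lambda_1)+\Omega\mu\,\Re\frac1{\Lambda-\Lambda_2}\le C_*\frac\mu\gamma,
\]
which is false for large $\gamma$. Hence $\Re(\Lambda-\mu)\le-\mu/2-\eps\delta K^2$. This proves (D1) and (D2).

Finally, fix $\delta$. The quadratic part of $P_\delta$ in the variables $(\Lambda,K,\xi_2)$ is
\[
\delta\bar r\big((\Lambda-iK\beta_1)(\Lambda-iK\beta_2)+\Omega\mu\big).
\]
Its roots are distinct for every real $\xi\ne0$, and (D3) follows by homogeneity. \qed

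\section{Proof of Theorem \ref{t:main}}\label{s:non}

From now on the wave is fixed, and constants may depend on it. Written in the coordinates given by a phase $\psi$, the wave itself becomes
\[
\bar U^\psi=\big(\bar v_1,\,0,\,(1+\psi_{x_1})\bar v_3,\,\bar Y\big)(x_1+\psi,z).
\]
Its linear part in $\psi$ is $\cT\psi=\psi\bar U_{x_1}+\psi_{x_1}(\bar v_3e_3,0)$. To record conservation of mass, we consider the linear problem in the form
\begin{equation}\label{lin}
\cL U=\mathbf D\mathbf f+(0,g_*),\qquad\mathbf f=(f,g_0,g_1),\qquad\mathbf D\mathbf f=(\cD f,\ \d_tg_0+\dv g_1).
\end{equation}
On a cell, $\mathbf f$ is measured in $\Z\times H^1_tH^{7/2}\times L^2_tH^{9/2}$.

\subsection{Spectral preparation}

Let $\mathcal S(\lambda,\xi)$ be the solution operator of \eqref{lin} on Bloch waves. Let $\hat g_*$ be the Fourier coefficient of $g_*$ of index $n=0$.

\begin{lemma}\label{l:prep}
There are $\lambda_0,\xi_0,\eps>0$ such that $\mathcal S$ is analytic in $\lambda$ and uniformly bounded for $\Re\lambda\ge-\eps$, outside the set $\{|\lambda|<\lambda_0,\ |\xi|\le\xi_0\}$. On the closure of that set, $|\lambda_\pm|<\lambda_0/2$ and
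\[
\mathcal S=\frac{\mathcal C_V-\cT\mathcal C_\psi}{(\lambda-\lambda_+)(\lambda-\lambda_-)} .
\]
Here $\mathcal C_V$ and $\mathcal C_\psi$ are analytic, and $\mathcal C_\psi$ takes values in the multiples of $e^{\lambda t+i\xi\cdot x}$. With $\rho=|\lambda|+|\xi|$,
\begin{equation}\label{res}
\|\mathcal C_V(\mathbf f,g_*)\|+\rho\,|\mathcal C_\psi(\mathbf f,g_*)|\le C\rho\big(|\hat g_*|+\rho\|(\mathbf f,g_*)\|\big).
\end{equation}
\end{lemma}
\begin{proof}
The first assertion follows from (i), (ii), (D1) and compactness. Near the origin, $\mathcal S=\mathcal S_0+\mathcal UT^{-1}\mathcal G$. Here $\mathcal S_0$ solves the modified problem with $\eta=0$, $\mathcal G$ gives the resulting defect in the dropped equations, and $\mathcal U\eta$ solves the modified problem with zero data. All three are analytic, and $\det T$ is a nonvanishing factor times $(\lambda-\lambda_+)(\lambda-\lambda_-)$.

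Let $\mathbf y=\mathcal G(\mathbf f,g_*)$. Because the kinematic equation is in divergence form, $|y_0|\le C(|\hat g_*|+\rho\|(\mathbf f,g_*)\|)$. Property \eqref{struct} holds in the variables $(\lambda,\xi)$, since $\mu$ is quadratic in $\xi_2$. By the cofactor formula, the $\varphi'$ component of $(\operatorname{adj}T)\mathbf y$ is $O(|y_0|+\rho|\mathbf y|)$. The other components are $O(\rho|y_0|+\rho^2|\mathbf y|)$. Finally, $6\delta^3\mathcal U\varphi'=\cT e^{\lambda t+i\xi\cdot x}+O(\rho)$. We use this leading term to define $\mathcal C_\psi$, and put everything else in $\mathcal C_V$.
\end{proof}

\subsection{Linearized bounds}

Fix a smooth function $\chi$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=1$ for $t\ge2$.

\begin{proposition}\label{p:lin}
Let $\mathbf f$ and $g_*$ be supported in $0\le t\le2$. Then \eqref{lin} has a solution $U=V-\cT\psi$, where $V$ and $\psi$ are linear in the data and vanish for $t\le0$, such that for $q=1,2$
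\[
\|(V,\d\psi)(t)\|_2+\|\psi(t)\|_{L^\infty}\le C(1+t)^{-1/q}\sup_{t'}\|\mathbf f(t')\|_q+C(1+t)^{-1/2}\|g_*\|_{L^2_t(L^1\cap H^{7/2})}.
\]
\end{proposition}
\begin{proof}
Take the Bloch transform in $x_1$ and the Fourier transform in $x_2$. Plancherel's identity holds for $\|\cdot\|_2$. For each $\xi$, the transform is bounded by $C\|\cdot\|_1$. For $|\xi|\le\xi_0$, define the critical part of the solution to be the time convolution of the data with
\begin{equation}\label{crit}
\chi(t)\sum_\pm\frac{e^{\lambda_\pm t}}{\lambda_\pm-\lambda_\mp}\,(\mathcal C_V-\cT\mathcal C_\psi)(\lambda_\pm,\xi).
\end{equation}
The terms containing $\mathcal C_\psi$ define $\psi$.

The Laplace transform of \eqref{crit} has the same poles and residues as $\mathcal S$, and it decays rapidly as $|\lambda|\to\infty$ in $\Re\lambda\ge-\eps$. Being a divided difference at $\lambda_\pm$, it is bounded on $|\lambda|=\lambda_0$ uniformly in $\xi$. By the maximum principle, its difference from $\mathcal S$ is analytic and uniformly bounded in $\Re\lambda\ge-\eps$. For $|\xi|>\xi_0$ the same is true of $\mathcal S$ itself. By the theorems of Plancherel and Paley--Wiener, the noncritical part $V^{\rm r}$ of the solution vanishes for $t\le0$ and satisfies
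\[
\int e^{2\eps t}\|V^{\rm r}(t)\|_2^2\,dt\le C\sup_{t'}\|(\mathbf f,g_*)(t')\|_2^2 .
\]
Since the time windows overlap, $\|V^{\rm r}(t)\|_2$ decays exponentially.

The critical part is smooth in $t$. For $t\le5$ it is bounded, together with its derivatives, because the divided differences in \eqref{crit} are bounded uniformly in $\xi$. For $t\ge5$ the cutoff plays no role. By (D2), (D3) and \eqref{res}, the transforms of $V-V^{\rm r}$, of $|\xi|\psi$, and of each derivative of $\psi$ are then bounded by
\[
Ce^{-\eps|\xi|^2t}\int_0^2\big(|\hat g_*(\xi,t')|+|\xi|\,\|(\mathbf f,g_*)(\xi,t')\|\big)\,dt' .
\]
Here $\hat g_*$ is the ordinary Fourier transform, and is bounded by the $L^1$ norm. Let $\mathsf e=e^{-\eps|\xi|^2t}$ on $\RM^2$. The proposition follows from
\[
\||\xi|\mathsf e\|_{L^2}+\|\mathsf e\|_{L^1}\le Ct^{-1},\qquad
\||\xi|\mathsf e\|_{L^\infty}+\|\mathsf e\|_{L^2}+\||\xi|^{-1}\mathsf e\|_{L^1}\le Ct^{-1/2}.
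\]
For real data we take real parts.
\end{proof}

\subsection{Nonlinear preparations}

Let $\mathcal E(V,\psi)$ denote the pair of left-hand sides in \eqref{sys}, evaluated at $U=\bar U+V$.

\begin{lemma}\label{l:non}
We have $\mathcal E(V,\psi)=\cL(V-\cT\psi)+\mathbf D\mathbf N(V,\d\psi)$, where $\mathbf N(0)=0$. For pairs $\mathbf v=(V,\d\psi)$ and $\mathbf v'$ that are small in $\|\cdot\|_2$,
\[
\|(\mathbf N(\mathbf v)-\mathbf N(\mathbf v'))(t)\|_1\le C\big(\|\mathbf v(t)\|_2+\|\mathbf v'(t)\|_2\big)\|(\mathbf v-\mathbf v')(t)\|_2 .
\]
\end{lemma}
\begin{proof}
For each smooth $\psi$ we have $\mathcal E(\bar U^{\tau\psi}-\bar U,\tau\psi)=0$. Differentiating at $\tau=0$ identifies the linear part. The first component of $\mathbf N$ is the Taylor remainder of $\cF$. The others are $g_0=\psi_{x_1}\eta$ and $g_1=-\psi_t\eta\,e_1$, where $\eta=h-\bar h$ lies in $L^2_tH^{9/2}\cap H^1_tH^{7/2}$. By Lemma~\ref{l:an}, the quadratic estimate holds on each cell. Integrate it in $x$ and use the Cauchy--Schwarz inequality.
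\end{proof}

We lift the initial data by $V_I=(1-\chi(t))(U_0-\bar U)$, so that $\|V_I(t)\|_2\le CE_0$.

\begin{lemma}\label{l:init}
We can write $\mathbf 1_{t>0}\,\mathcal E(V_I,0)=\mathbf D\mathbf f_I+(0,g_*)$, with data supported in $0\le t\le2$ and
\[
\sup_t\|\mathbf f_I(t)\|_2+\|g_*\|_{L^2_t(L^1\cap H^{7/2})}\le CE_0 .
\]
\end{lemma}
\begin{proof}
In the kinematic equation take $g_*=-\chi'(t)(h_0-\bar h)$ and $g_0=0$. The rest is a divergence, and $g_1$ is allowed to jump in time.

Let $f=(F,S,H)=\cF(\bar U+V_I,0)-\cF(\bar U,0)$, so that $H=0$. We must avoid a jump of $S$ at $t=0$. For $t\le1$, the triple $f$ is independent of $t$. The horizontal components of $Se_3$ at $z=1$ represent the tangential stress, so they vanish by compatibility. Since $\int_{z=1}S_{33}w_3=\int\nabla S_{33}\cdot w$ for test fields $w$, we get $\cD f=\cD f'$ for $t\le1$, where $f'=(F-\dv S+\nabla S_{33},0,0)$. As first component of $\mathbf f_I$ we take $\chi(2t)f+\mathbf 1_{t>0}(1-\chi(2t))f'$.
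\end{proof}

\subsection{Nonlinear iteration}

We seek $V=V_I+V'$ and $\psi$, with $V'$ and $\psi$ vanishing for $t\le0$, such that for all $t\in\RM$
\begin{equation}\label{fix}
\cL(V'-\cT\psi)=-\mathbf D\big(\mathbf N(V_I+V',\d\psi)-\mathbf N(V_I,0)\big)-\mathbf 1_{t>0}\,\mathcal E(V_I,0).
\end{equation}
For $t>0$ this is the equation $\mathcal E(V,\psi)=0$. We use the norm
\[
\mathsf N=\sup_{t\ge0}\,(1+t)^{1/2}\big(\|(V',\d\psi)(t)\|_2+\|\psi(t)\|_{L^\infty}\big).
\]
The difference of the $\mathbf N$'s in \eqref{fix} vanishes for $t\le0$. Split it by a smooth partition of unity into pieces supported in $[n,n+2]$, $n\ge0$. By Lemma~\ref{l:non}, the $n$th piece is at most $C(E_0+\mathsf N)\mathsf N(1+n)^{-1}$ in $\|\cdot\|_1$. Apply Proposition~\ref{p:lin} to each piece with $q=1$, and to the data of Lemma~\ref{l:init} with $q=2$. Since
\[
\sum_{0\le n\le t}(1+t-n)^{-1}(1+n)^{-1}\le C(1+t)^{-1/2},
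\]
the sum of these solutions has norm at most $CE_0+C(E_0+\mathsf N)\mathsf N$. The same estimate for differences shows that, for small $E_0$, this procedure is a contraction on the ball $\mathsf N\le2CE_0$. Its fixed point is a global solution with the prescribed initial data.

The $L^2$ bounds in the theorem are contained in $\mathsf N\le2CE_0$. Since $\X\subset L^\infty$, we also have
\[
\|U(t)-\bar U^\psi(t)\|_{L^\infty}\le C\big(\|(V,\d\psi)(t)\|_2+\|\psi(t)\|_{L^\infty}\big)\le CE_0(1+t)^{-1/2}.
\]
Undoing the change of variables $x_1\mapsto x_1+\psi$ gives \eqref{decay}. \qed

\appendix

\section{Appendix: The flat film}\label{a:flat}

We use Korn's inequality on a slab \cite{B1}. For a mode with real $k$ vanishing at $z=0$, it gives $\|\mathbb Du\|^2\ge\eps(\|u'\|^2+[k]^2\|u\|^2)$.

\subsection{Absence of other instabilities}

\begin{lemma}\label{l:OS}
Let $R=R_c\le15$, and let $W$ be large. Then \eqref{flat} with zero data has no nontrivial solution with $k\in\RM^2\setminus\{0\}$ and $\Re\lambda\ge0$.
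\end{lemma}
\begin{proof}
Suppose that there are such solutions along a sequence $W\to\infty$. We pass to subsequences freely.

\emph{Case 1: $W|k|^3$ is bounded.} Then $k\to0$, so $\fa$ is coercive uniformly in $\Re\lambda\ge0$. Thus $q^0$ and $q^1/|k|$ are bounded, and $\lambda=-ik\cdot q\to0$. Let $\lambda_*^0$ be the root $\lambda_*$ for $W=0$. The dispersion relation becomes
\[
\lambda-\lambda_*^0(k)=-W|k|^4\big(\tfrac13+o(1)\big).
\]
By \eqref{disp}, $\Re\lambda_*^0\le C_*|k|^4$. So $\Re\lambda<0$, a contradiction.

\emph{Case 2: $W|k|^3\to\infty$.} Following Squire, test \eqref{flat} with fields in the plane spanned by $k$ and $e_3$. This gives a closed problem for $\eta$ and the projection of $u$ onto that plane. If the projection vanishes, so does $\eta$, and the remaining component vanishes by its energy identity. So we replace $u$ by its projection $(\phi',-i|k|\phi)$, and normalize it by $\|u'\|^2+[k]^2\|u\|^2=1$.

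Testing with a fixed stream function $\phi_0$ such that $\phi_0(1)=1$ and $\phi_0'(1)=0$ gives
\[
W|k|^3|\eta|\le C_*(|\lambda+ik_1|+[k]^2).
\]
Since $|\lambda+ik_1||\eta|=|u_3(1)|\le1$, we get $W|k|^3|\eta|^2\le C_*(1+[k]^2|\eta|)$. Hence $\eta\to0$. Testing with $u$ and using $\Re\lambda\ge0$, we obtain
\begin{equation}\label{en}
\eps_*\le\tfrac12\|\mathbb Du\|^2\le2R_c|k|\,\|\phi\|\|\phi'\|+o(1).
\end{equation}
So $|k|$ tends to neither $0$ nor $\infty$, and $\phi$ has a nonzero weak limit in $H^2$. If $|\lambda|\to\infty$, this limit solves $\phi''=|k|^2\phi$ with $\phi(0)=\phi'(0)=0$, which is impossible. So $\lambda$ is bounded, and the kinematic equation gives $\phi(1)=0$ in the limit.

For the limit, $\tau=\|\phi'\|/\|\phi\|\ge\pi$. By the Cauchy--Schwarz inequality,
\[
\tfrac12\|\mathbb Du\|^2=\|\phi''-|k|^2\phi\|^2\ge(\tau^2+|k|^2)^2\|\phi\|^2\ge\frac{16}{3\sqrt3}|k|\tau^3\|\phi\|^2>30|k|\,\|\phi\|\|\phi'\| .
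\]
This contradicts \eqref{en}.
\end{proof}

\subsection{Proof of Proposition \ref{p:flat}}

First let $k$ be real and $\Re\lambda\ge-1$. Put $\rho^2=|\lambda|+[k]^2$ and $\|u\|_\rho=\rho\|u\|+\|u'\|$. Let $\mathsf d$ be the cell norm of the data, divided by $[k]^2\|e^{\lambda t}\|_{L^2(-1,0)}$. The interpolation inequality $\|S\|^2\le C\|S\|_{H^1}\|S\|_{H^{-1}}$ on the cube gives
\[
\|F\|+\rho\|S\|+\|S'\|+[k]^{3/2}|g|\le C\mathsf d .
\]
We claim that
\begin{equation}\label{goal}
\rho\|u\|_\rho+(|\lambda|+[k])[k]^{3/2}|\eta|\le C\mathsf d .
\end{equation}

\emph{Large $\rho$.} Korn's inequality gives $|\fa(u,u)|\ge\eps\|u\|_\rho^2$. Divergence-free fields satisfy
\[
|w_3(1)|\le C[k]^{1/2}\rho^{-1}\|w\|_\rho,\qquad |w_1(1)|\le C\rho^{-1/2}\|w\|_\rho .
\]
Let $u^{(j)}$ solve $\fa(u^{(j)},w)=\overline{w_j(1)}$. Let $u^f$ solve the first equation of \eqref{flat} with $\eta=0$, so that $\rho\|u^f\|_\rho\le C\mathsf d$. With $\mathsf g=G+W|k|^2$, we have $u=u^f-\mathsf g\eta u^{(3)}+2\eta u^{(1)}$ and
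\[
\big(\lambda+ik_1+\mathsf g\,u^{(3)}_3(1)-2u^{(1)}_3(1)\big)\eta=g+u_3^f(1)=O([k]^{-3/2}\mathsf d).
\]
The coefficient of $\eta$ is $\lambda+O([k])$, and its last term is $O(1)$. If $|\lambda|\le C[k]$, then $\rho\sim|k|$ and
\[
\Re u_3^{(3)}(1)=\Re\fa(u^{(3)},u^{(3)})\ge\eps\|u^{(3)}\|_\rho^2\ge\eps'/|k| .
\]
The last inequality comes from testing with a field concentrated within $1/|k|$ of the surface. So in all cases the coefficient has modulus at least $\eps(|\lambda|+[k])$, and \eqref{goal} follows.

\emph{Bounded $\rho$.} Here the problem is Fredholm of index zero. For $R=R_c$, $\Re\lambda\ge0$ and $(\lambda,k)\ne0$, it is injective. This is Lemma~\ref{l:OS} if $k\ne0$; if $k=0$, then $u_3=0$, so $\eta=0$ and $u=0$. Compactness now gives $\eps_0$ and \eqref{goal}.

\emph{The remaining derivatives.} Test with $w=(\phi'\mathbf e,-ik\cdot\mathbf e\,\phi)$, where $\phi\in C_c^\infty(0,1)$ and $\mathbf e$ is a horizontal unit vector. We find that $\mathsf u=\mathbf e\cdot(u'-Se_3)$ satisfies $(\mathsf u'-f_1)'=[k]f_2$, where $[k]\|\mathsf u\|+\|f_1\|+\|f_2\|\le C\mathsf d$. Poincar\'e's inequality on intervals of length about $1/[k]$ gives
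\[
\|\mathsf u'-f_1\|\le C\big(\|f_2\|+[k]\|\mathsf u\|+\|f_1\|\big).
\]
Together with $\dv u=0$, this yields $\|u''\|\le C\mathsf d$. The bound for $Y$ in $\cH^{3,2}$ follows from \eqref{goal} and the Dirichlet problem. The bound for $v$ follows from those for $u$ and $Y$.

\emph{Complex $k$.} Parametrize divergence-free fields by their horizontal components. Adding an imaginary part to $k$ then changes the operator by $O(|\Im k|)$ in the above norms. A Neumann series completes the proof. \qed

\section{Appendix: Existence of the waves}\label{a:ex}

We prove Proposition~\ref{p:ex}. The selection of $a_0$ below is the analog of the one found for \eqref{gks} in \cite{EMR}.

Measure a steady function $U(x_1,z)$ of period $2\pi/(\delta\varpi)$ by the norm of $X\mapsto U(X/\delta+\cdot)$ in $H^{10}_{\rm per}(\X)$. Fourier modes are orthogonal for this norm, and it controls the cell norms of $U$ and of its first four $x_1$-derivatives. Since $\cF$ acts pointwise in $X$, Lemma~\ref{l:an} makes it analytic in this norm, with bounds independent of $\delta$.

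Drop the low modes of the kinematic equation and prescribe $\Pi(h-1)=6\delta^2\varphi$. By Proposition~\ref{p:flat} and the implicit function theorem, the remaining equations have a unique small solution $U=U_N+U^{(1)}+O(\delta^4)$. By uniqueness and reflection symmetry, $v_2=0$.

Put $R=R_c+\frac{15}4\gamma a\delta^2$. The dropped equation of index $0$ is automatically satisfied. Divide the others by $12i\delta^5K_ne$. By \eqref{disp} and \eqref{quad} they become
\begin{equation}\label{prof}
\Pi\Big(\varphi''-\hat c\varphi+6\varphi^2+\gamma\delta\big(a\varphi+\varphi''+\tfrac D2\varphi^2\big)'+\mathcal R_1\varphi+\mathcal R_2(\varphi)\Big)=\text{constant}.
\end{equation}
Here $\mathcal R_1$ is a multiplier of size $O(\delta^2[K]^4)$. The map $\mathcal R_2:H^{12}\to H^{10}$ is analytic and $O(\delta^2)$ on bounded sets. We look for a solution in the form
\[
\varphi=\Pi s+\delta\varphi_1-\av{s+\delta\varphi_1},\qquad\hat c=4(1+\kappa)-12\av{s+\delta\varphi_1},\qquad\varphi_1=\Pi\varphi_1\perp s'.
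\]
After division by $\delta$ and a choice of the constant, \eqref{prof} is a perturbation of the Galerkin truncation of
\begin{equation}\label{lim}
\mathsf H\varphi_1+\gamma as'=-\gamma\big(s''+\tfrac D2(s-s_1)^2\big)' .
\end{equation}
The periodic kernel of the Lam\'e operator $\mathsf H$ is spanned by $s'$, because this Lam\'e polynomial belongs to a simple band edge \cite{MW}. Hence the left side of \eqref{lim} is an isomorphism from $(H^{12}\cap\{s'\}^\perp)\times\RM$ to $H^{10}$. Its truncations are uniformly invertible, since $\mathsf H$ is a compact perturbation of $\d_X^2-1$.

The perturbation tends to zero with $\delta$ at the smooth solution of \eqref{lim}. On bounded sets its Lipschitz constant is $O(k_0)+O(\delta)$. The first contribution comes from the multipliers $\gamma\delta\d_X^3$ and $\mathcal R_1$, and its constant is independent of $k_0$. So for small $k_0$ and $\delta$ the contraction principle gives a solution $(\varphi_1,a)$, which converges to that of \eqref{lim}.

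Pair \eqref{lim} with $s'$, and use $\av{s''^2}=(12\nu-4(1+\kappa))\sigma$. This gives $a\to a_0$, and shows that $a_0>0$ when $D$ is small. Finally, we may keep $n_\delta$ fixed while $\delta$ varies by a factor of four. The solution is then continuous in $\delta$. By the intermediate value theorem, every small positive value of $R-R_c$ is attained. \qed

\end{document}
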